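\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Acceleration of geodesic flows]
{Acceleration of geodesic flows without recurrence, and on arbitrary two-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a geodesic flow on a closed manifold, perturbed by a potential that is driven by an external flow. Gidea and de la Llave found orbits with linear energy growth when the geodesic flow has a transverse homoclinic orbit and the external orbit is uniformly recurrent. We remove each of these hypotheses in turn.

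First, recurrence is unnecessary. For one open and dense set of potentials, every external flow and every initial state, some orbit gains energy in proportion to the length of the external orbit. This order of growth is optimal.

Second, for \emph{every} smooth metric on the two-torus, a $C^\infty$-generic time-periodic potential has an orbit whose energy tends to infinity. The same holds on flat tori of any dimension at least two. This proves Mather's escape conjecture for these systems. The proof uses neither an invariant cylinder nor quantitative regularity of barrier functions in the cohomology class. They are replaced by a measure estimate on a finite grid of classes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The acceleration problem}
Mather \cite[\S13]{M93} conjectured that a time-periodic convex Lagrangian on a closed manifold of dimension at least two acquires an orbit escaping to infinity when a $C^\infty$-generic periodic potential is added to it. In unpublished work he found orbits of unbounded energy for generic perturbations of \emph{generic} geodesic flows on $\T^2$. Other proofs and extensions appear in \cite{BT,DLS00,DLS06}, and linear growth in \cite{Pi,GT}. Gidea and de la Llave \cite{GL} obtained linear growth for generic potentials driven by a uniformly recurrent orbit of an external flow.

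These works take their hyperbolicity from the metric: they need a hyperbolic closed geodesic with a transverse, or topologically transverse, homoclinic orbit. The conjecture, on the other hand, allows any metric and perturbs only the potential.

\subsection{The model and the new mechanism}
We keep the model of \cite{GL} and prove two results about it. Under the hypotheses of \cite{GL} on the metric, we determine the order of the fastest energy growth for every external orbit. For periodic forcing on $\T^2$, we obtain escape with no hypothesis on the metric.

The second result needs a new argument. As usual in variational constructions, we move along a line of cohomology classes by means of excursions that leave the Mather set and return to it. The known obstacle is that the minimizing excursions must be shown not to form a continuum, for uncountably many classes at once. We use only a grid of classes, of spacing $\eta$. One can pass between neighboring classes unless three substantially different excursions all minimize the action up to $O(\eta)$. In a fixed finite-dimensional family of potentials, concavity shows that this happens on a set of measure $O(\eta^2)$. A unit interval contains only $1/\eta$ neighboring pairs, so most potentials allow all the passages.

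\subsection{Contents of the paper}
Section \ref{sec:main} states the results. Section \ref{sec:geo} treats general external flows and is independent of the later sections. Section \ref{sec:var} collects the variational tools. Section \ref{sec:links} constructs the passages between neighboring classes, and Section \ref{sec:orbits} finds orbits that follow infinitely many of them. Section \ref{sec:walls} verifies the hypothesis of this construction for geodesic flows at high energy.

\subsection{Related works}
The rule used in Section \ref{sec:geo}, which is to follow whichever periodic orbit currently gains energy fastest, is due to Gelfreich and Turaev \cite{GT}. They also give criteria for linear growth under non-periodic forcing. We add a generic condition that is independent of the external flow, and estimates that remain sharp when the external motion slows down.

Changing the cohomology class along a connecting orbit goes back to \cite{M93}. Double covers, and perturbations supported away from the Aubry set, are used in the theory developed in \cite{CY,Be08,BKZ,KZ,CX}. The genericity proofs in that theory rely on a normally hyperbolic cylinder and on H\"older dependence of barrier functions on a parameter. An arbitrary metric need not provide such a cylinder. Lemma \ref{lem:generic} is due to Ma\~n\'e \cite{Ma} and Bernard--Contreras \cite{BC}, and Lemma \ref{lem:triangle} is a quantitative form of their convexity argument. For semicontinuity results akin to Lemmas \ref{lem:cont} and \ref{lem:wall}, see \cite{Be10}. Recently Du \cite{Du} proved generic escape for twist maps in the $C^{1,\alpha}$ topology, leaving the $C^\infty$ conjecture open.

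\section{Set-up and main results}\label{sec:main}

\subsection{The coupled system}
Let $(M,g)$ be a smooth, closed, connected Riemannian manifold. Let $X$ be a $C^1$ vector field on a closed Riemannian manifold $N$ of dimension $d\ge1$, and let $\theta(t)$ be the orbit of $\theta_0\in N$. A potential $V:M\times N\to\R$ defines the Lagrangian $\frac12|\dot x|^2-V(x,\theta(t))$. Along a solution, the energy $H(t)=\frac12|\dot x|^2+V(x,\theta(t))$ satisfies
\begin{equation}\label{eq:Hdot}
\dot H(t)=f_t(x(t)),\qquad f_t=\partial_\theta V(\cdot,\theta(t))\,X(\theta(t)).
\end{equation}
Hence every solution obeys
\begin{equation}\label{eq:upper}
|H(t)-H(0)|\le\|\partial_\theta V\|_\infty\,\ell(t),\qquad
\ell(t)=\int_0^t|X(\theta(t'))|\,dt'.
\end{equation}

\subsection{Assumptions on the geodesic flow}
The following hypotheses of \cite{GL} are assumed only in Theorem \ref{thm:length}.

\smallskip
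\textsl{A1. The geodesic flow on $T^1M$ has a hyperbolic periodic orbit.}

\textsl{A2. This orbit has a transverse homoclinic orbit.}

\subsection{Statement of the results}

\begin{thm}\label{thm:length}
Assume A1 and A2, and let $2\le r\le\infty$. There is a $C^1$-open, $C^r$-dense set $\mathcal V'\subset C^r(M\times N)$, and for each $V\in\mathcal V'$ a constant $c>0$, with the following property. For every $X$, every $\theta_0$ and every sufficiently large initial speed, there is a solution with that initial speed such that
\[
H(t)\ge H(0)+c\,\ell(t)-C\qquad\text{for all }t\ge0.
\]
Here $C$ depends only on $V$ and $X$.
\end{thm}

By \eqref{eq:upper}, for $V\in\mathcal V'$ unbounded growth occurs \emph{if and only if} $\ell(t)\to\infty$, and linear growth occurs \emph{if and only if} $\liminf\ell(t)/t>0$. The closure of a non-stationary uniformly recurrent orbit is minimal, so it contains no zero of $X$. Thus the linear growth theorems of \cite{GL} are special cases.

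For the remaining results the forcing is periodic: $N=\T=\R/\Z$ and $\theta(t)=t$. Put $Q=M\times\T$. We call $V\in C^\infty(Q)$ \emph{escaping} if some solution has $H(t)\to\infty$ as $t\to+\infty$.

\begin{thm}\label{thm:torus}
The escaping potentials form a residual subset of $C^\infty(Q)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $M=\T^2$ and $g$ is any smooth metric;
\item[(ii)] $(M,g)$ is a flat torus of dimension at least two;
\item[(iii)] for some non-zero cohomology class, the Aubry set of the geodesic flow consists of finitely many closed geodesics, and these do not span $H_1(M;\Z/2)$.
\end{enumerate}
\end{thm}

Every metric on a closed surface of negative Euler characteristic satisfies A1 and A2 \cite{Ka}. The two theorems therefore give:

\begin{cor}
Mather's conjecture holds for every smooth time-periodic Lagrangian $\frac12|\dot x|^2-V_0(x,t)$ on a closed orientable surface of positive genus.
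\end{cor}

Theorem \ref{thm:torus} comes from a criterion valid in any dimension. A \emph{wall} consists of a connected double cover $\pi:\hat M\to M$, with involution $\iota$, and a smooth function $\sigma:\hat M\times\T\to\R$ with $\sigma(\iota x,t)=-\sigma(x,t)$. Then $|\sigma|$ is a function on $Q$, and we put $Q_r=\{|\sigma|\le r\}$. Let $\omega_0,\omega$ be closed $1$-forms on $M$ with $[\omega]\ne0$, and write
\[
\omega_s=\omega_0+s\omega,\qquad L_V=\tfrac12|\dot x|^2-V(x,t).
\]

\begin{thm}\label{thm:wall}
Fix a wall, an open set $\cU\subset C^\infty(Q)$ and an integer $s_*$. Suppose that, for all $V\in\cU$ and $s\ge s_*$, the projection to $Q$ of the Mather set of $L_V-\omega_s$ is disjoint from $Q_3$. Then the escaping potentials are residual in $\cU$.
\end{thm}

\subsection{Examples and limitations}
If $\theta(t)$ spirals into a weak focus, $\dot z=iz-|z|^2z$, Theorem \ref{thm:length} gives growth of exact order $t^{1/2}$. Theorem \ref{thm:torus} covers all tori of revolution, whose geodesic flows are integrable, even when the shortest parallels are degenerate and form a Cantor set.

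The linear rate cannot be kept in Theorem \ref{thm:torus}. On the standard flat torus, $H(t)=O(t^\eps)$ for every smooth periodic potential, every solution and every $\eps>0$ \cite{Bam}. We do not prove the full conjecture. In particular, we do not treat arbitrary metrics on the sphere, the projective plane, the Klein bottle, or manifolds of higher dimension.

\section{Geometric method}\label{sec:geo}

\subsection{Generic set of potentials}
By the Birkhoff--Smale theorem, the geodesic flow $\varphi$ has a compact transitive hyperbolic set $\Lambda\subset T^1M$ with infinitely many periodic orbits. Choose periodic orbits $\lambda_0,\dots,\lambda_{2d}$ in $\Lambda$ with distinct images in $M$. Let $\mu_i$ be normalized arc length along $\lambda_i$, viewed on $M$, and put $V_i(\theta)=\int V(\cdot,\theta)\,d\mu_i$. Define
\[
\mathcal V'=\{V:\ (V_1-V_0,\dots,V_{2d}-V_0):N\to\R^{2d}\text{ is an immersion}\}.
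\]
This set is $C^1$-open. Distinct closed geodesics meet in finitely many points, so there are smooth functions $\phi_i$ on $M$ with $\int\phi_i\,d\mu_j=\delta_{ij}$. Adding $\sum\phi_i(x)w_i(\theta)$ to $V$ adds $w_i$ to $V_i$. Whitney's immersion theorem therefore shows that $\mathcal V'$ is dense.

Fix $V\in\mathcal V'$, and let $\bar V$ be the mean of $V_0,\dots,V_{2d}$. By compactness there is $c>0$ such that
\begin{equation}\label{eq:best}
\max_i dV_i(\xi)-d\bar V(\xi)\ge4c|\xi|\qquad\text{for all }\xi\in TN.
\end{equation}

\subsection{Unstable disks at high speed}
Put $v=|\dot x|$ and $z=(x,\dot x/v)$. With arc length as the independent variable, the equations of motion are
\[
z'=G(z)+v^{-2}Y(z,\theta(t)),\qquad t'=v^{-1},\qquad v'=-v^{-1}\partial_xV(x,\theta(t))\,z.
\]
Here $G$ generates $\varphi$, and $Y$ is the vertical lift of the component of $-\nabla V$ normal to $z$. As $v\to\infty$, this vector field tends to $(G,0,0)$ in $C^1$, uniformly in $t$ and $\theta_0$.

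Choose $T$ so that, for $T'\ge T$, the maps $D\varphi_{T'}|E^s$ and $D\varphi_{-T'}|E^u$ have norm at most $1/8$ on $\Lambda$. A \emph{$\delta$-step} from $p\in\Lambda$ to $p'\in\Lambda$ is a time $T'\in[T,2T]$ with $\operatorname{dist}(\varphi_{T'}p,p')\le\delta$. By transitivity and compactness, any two points of $\Lambda$ are joined by a number of $\delta$-steps that is bounded in terms of $\delta$.

On the local section $\exp_p(E^u_p\oplus E^s_p)\times\R^2$ we use coordinates $(z^u,z^s,t,v)$ and the maximum of the four norms. A \emph{$\rho$-disk at $p$} is the graph of a $1$-Lipschitz map $z^u\mapsto(z^s,t,v)$ over $\{|z^u|\le\rho\}$, with $|z^s|\le\rho$. On such a disk, $t$ and $v$ vary by at most $2\rho$.

\begin{lem}\label{lem:disk}
For every small $\rho$ there are $\delta,v_*>0$ as follows. Given a $\delta$-step $T'$ from $p$ to $p'$, every $\rho$-disk at $p$ on which $v\ge v_*$ has a compact subset that flows onto a $\rho$-disk at $p'$. The connecting orbits have length $T'+O(\rho)$ and stay $O(\rho)$-close to the orbit of $p$.
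\end{lem}

\begin{proof}
Take $\rho$ small, and then $\delta$ and $1/v_*$ small. On $|z^u|,|z^s|\le\rho$ the Poincar\'e map between the sections is $(Az^u,Bz^s,t,v)+e$, where $A,B$ are linear, $\|A^{-1}\|,\|B\|\le1/4$, $\operatorname{Lip}e\le1/10$ and $|e|\le\rho/10$. By the contraction principle, each value $|z^u|\le\rho$ is attained exactly once on the image of the disk. Along the disk, a difference $\Delta$ in $z^u$ becomes at least $3\Delta$, while the other coordinates of the images differ by at most $2\Delta$. Finally, the new $z^s$ has norm at most $\rho/4+\rho/10$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:length}}
Fix $\eps=c/2$. Since $X$ is Lipschitz, Gronwall's inequality shows that $X(\theta(t))$ changes by $O(h)|X(\theta(t))|$ during a short time $h$. Also, $\partial_\theta V$ is uniformly continuous. So we can choose $h$, and then $\rho\ll h$, such that
\begin{equation}\label{eq:relative}
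|f_{t'}(x')-f_t(x)|\le\eps|X(\theta(t))|,\qquad |X(\theta(t'))|\le2|X(\theta(t))|
\end{equation}
whenever $|t'-t|\le3h$ and $x,x'$ are within the distance $O(\rho)$ of Lemma \ref{lem:disk}.

Start with the disk $\{z^s=0,\ t=0,\ v=\text{const}\}$ at a point of $\Lambda$, and proceed in stages. At the beginning of a stage, let $t_0,v_0$ be the coordinates of one point of the current disk, and put $\xi=X(\theta(t_0))$. Choose $i$ maximizing $dV_i(\xi)$. Apply Lemma \ref{lem:disk} along a bounded number of $\delta$-steps leading to $\lambda_i$, and then along $\lfloor hv_0/T\rfloor$ steps of length $T$ on $\lambda_i$.

Suppose that $v_0$ is large. Since $|\dot v|\le\|\nabla V\|_\infty$, we have $v=v_0+O(1)$ during the stage. Each orbit that completes the stage does so in a time $\Delta t\in[h/2,2h]$. By \eqref{eq:relative} and the bound $\|f_{t_0}\|_\infty=O(|\xi|)$, the time average of $f_t(x(t))$ over the stage differs from $\int f_{t_0}\,d\mu_i=dV_i(\xi)$ by at most $(\eps+O(\rho)+o(1))|\xi|$, as $v_0\to\infty$. For small $\rho$ and large $v_0$ this is at most $2\eps|\xi|$. Likewise, $\frac d{dt}\bar V(\theta(t))$ differs from $d\bar V(\xi)$ by at most $\eps|\xi|$. By \eqref{eq:Hdot} and \eqref{eq:best}, the increments over the stage satisfy
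\begin{equation}\label{eq:stage}
\Delta(H-\bar V)\ge(4c-3\eps)|\xi|\,\Delta t\ge c\,\Delta\ell .
\end{equation}

In particular, $H$ never falls more than a fixed constant below $H(0)$. If the initial speed is large, all the stages can therefore be carried out. The points of the first disk that complete $k$ stages form a decreasing sequence of non-empty compact sets. Take a point of their intersection and sum \eqref{eq:stage}. The theorem follows, because $\bar V$ is bounded, and $H$ and $\ell$ change by bounded amounts within a stage. \qed

\smallskip
The proof uses only that $g$ is $C^3$, that $\partial_xV$ is $C^1$, and that $\partial_\theta V$ is continuous.

\section{Variational method}\label{sec:var}

\subsection{Costs and minimizing measures}
For $V\in C^\infty(Q)$, let $-\alpha(s)$ be the minimum of $\int(L_V-\omega_s)\,d\mu$ over invariant probability measures on $TM\times\T$. The \emph{Mather set} is the union of the supports of the minimizing measures. We identify these measures with invariant measures of the time-one map. Put
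\[
A_s(\gamma)=\int\big(L_V-\omega_s+\alpha(s)\big)\,dt,\qquad
c_s(x,y)=\min_{\gamma(0)=x,\ \gamma(1)=y}A_s(\gamma).
\]
A \emph{path} is a sequence $x_0,\dots,x_n$ with $n\ge1$ steps. Its \emph{cost} is $\sum c_s(x_k,x_{k+1})$. We \emph{fill} it by joining consecutive points by minimizers. Let $\Phi_s(x,y)$ be the infimum of the costs of paths from $x$ to $y$.

We use the following standard facts \cite{M91,M93,Ma,Be08}.

\begin{enumerate}
\item[F1.] Minimizers exist and solve the Euler--Lagrange equation of $L_V$. Their speeds, the values of $c_s(x,y)$, and the Lipschitz constants of $c_s(x,y)$ and $\alpha(s)$ in all variables are bounded when $s$ and $\|V\|_{C^2}$ are bounded. The same holds on a finite cover.
\item[F2.] Closed paths have non-negative cost. Hence every path has cost at least $-\max|c_s|$. Moreover $|\Phi_s|\le\max|c_s|$, the Lipschitz bounds of $c_s$ in $x,y$ hold for $\Phi_s$, and $u=\Phi_s(x_*,\cdot)$ satisfies $u(y)-u(x)\le c_s(x,y)$ for any $x_*$.
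\item[F3.] If $\gamma$ is an orbit in the Mather set, then $A_s(\gamma|_{[m,n]})=-\Phi_s(\gamma(n),\gamma(m))$ for all integers $m<n$. The Mather set projects injectively to $Q$.
\item[F4.] Minimizing over holonomic measures, that is, limits of measures carried by closed curves of integer period, gives the same minimum and the same minimizers. The set of minimizing measures is upper semicontinuous in $(V,s)$.
\end{enumerate}

\subsection{A measure estimate}

\begin{lem}\label{lem:triangle}
Let $\mathcal P$ be a set, with maps $A:\mathcal P\to\R$ and $m:\mathcal P\to\R^\nu$. Suppose that $b(w)=\inf(A-w\cdot m)$ is finite on an open cube $I\subset[-1,1]^\nu$. Call $w\in I$ \emph{bad} if there are three elements of $\mathcal P$ satisfying $A-w\cdot m\le b(w)+\eps$ whose images under $m$ project, on some coordinate plane, to the vertices of a triangle that lies in $[-K,K]^2$ and contains a disk of radius $r$. Then the bad points lie in a set of measure at most $C\eps^2$, where $C$ depends only on $\nu,K,r$.
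\end{lem}

\begin{proof}
Fix the coordinate plane. Let $w$ be bad, and let $q$ be the center of the disk. For any $h$ in the plane, one of the three vertices satisfies $m\cdot h\ge q\cdot h+r|h|$. Thus
\begin{equation}\label{eq:cone}
b(w+h)\le b(w)+\eps-q\cdot h-r|h|\qquad\text{whenever }w+h\in I.
\end{equation}
Let $E$ be the set of $w\in I$ for which \eqref{eq:cone} holds with some $q\in[-K,K]^2$. It is closed in $I$, since the concave function $b$ is continuous. Suppose that $w$ and $w+h$ belong to $E$, with $h$ in the plane and with centers satisfying $|q-q'|\le r$. Adding their two inequalities gives $r|h|\le2\eps$. So each slice of $E$ parallel to the plane is covered by a bounded number of sets of diameter at most $2\eps/r$. Apply Fubini's theorem and sum over the planes.
\end{proof}

Let $\cR$ be the set of potentials that have a unique minimizing measure for each rational $s\ge s_*$, and at most two ergodic minimizing measures for each real $s\ge s_*$.

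\begin{lem}[\cite{Ma,BC}]\label{lem:generic}
The set $\cR$ is residual.
\end{lem}

\begin{proof}
We include a proof for the periodic setting. Let $W_1,W_2$ range over a countable dense subset of $C^\infty(Q)$, and $n$ over the positive integers.

For fixed $s$, consider the potentials $V$ having two minimizing measures whose integrals of $W_1$ differ by at least $1/n$. They form a closed set, by F4. It has empty interior, because along any line $V+wW_1$ the function $\alpha$ is convex in $w$, and so has only countably many corners.

Next consider the potentials for which, at some $|s|\le n$, the integrals of $(W_1,W_2)$ against three minimizing measures span a triangle containing a disk of radius $1/n$. This set is also closed. If $V+w_1W_1+w_2W_2$ belongs to it, with $|w_i|<1$, then the three measures minimize up to $O(\eta)$ at the point of $\eta\Z$ nearest to $s$. Apply Lemma \ref{lem:triangle} to the holonomic measures at each of these $O(1/\eta)$ points. Such $w$ form a set of measure $O(\eta)$ for every $\eta$, so again the interior is empty.

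By F3, distinct ergodic minimizing measures have mutually singular projections to $Q$. Hence every potential outside $\cR$ belongs to one of these countably many sets.
\end{proof}

\subsection{Long paths of bounded cost}
Given sets $B_1,\dots,B_q\subset M$, we \emph{prune} a path as follows. Move along it. On reaching a point of some $B_i$, delete all steps up to the last point of the path in $B_i$, keep the next step, and continue. At most one portion is deleted for each $i$, and both its ends lie in $B_i$. At most $q$ of the remaining steps start in $\bigcup B_i$.

\begin{lem}\label{lem:cont}
Suppose that there are only $q<\infty$ ergodic minimizing measures at $\bar s$. Choose points $a_1,\dots,a_q\in M$, one in the projected support of each at time $0$.
\begin{enumerate}
\item[(a)] Let $\rho,C>0$. If $n$ is large and $|s-\bar s|\le1/n$, every path with $n$ steps and cost at most $C$ has a point in one of the balls $B_i=B(a_i,\rho)$.
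\item[(b)] $\Phi_s\to\Phi_{\bar s}$ uniformly as $s\to\bar s$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Otherwise, close each of a sequence of counterexamples by one step and fill it. By F1 and F4, the resulting measures accumulate on a minimizing measure for $\bar s$ that gives no mass to the $B_i$ at time $0$. This is impossible, since it is a convex combination of the ergodic ones.

(b) As an infimum of continuous functions, $\Phi_s(x,y)$ is upper semicontinuous in $s$. For the opposite bound, take a path from $x$ to $y$ of cost at most $\Phi_s(x,y)+\rho$, with $\rho\le1$. By F2, the costs of its subpaths are uniformly bounded. Keep its first step and prune the rest. By (a), for $s$ near $\bar s$ the number of remaining steps is bounded in terms of $\rho$. Each deleted portion costs at least $-O(\rho)$, since moving one end by at most $2\rho$ closes it. Rejoining the remaining steps costs $O(q\rho)$. Hence
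\[
\Phi_{\bar s}(x,y)\le\Phi_s(x,y)+O(q\rho)+C_\rho|s-\bar s|.
\]
This gives pointwise convergence, and the Lipschitz bounds make it uniform.
\end{proof}

\section{Elementary building blocks}\label{sec:links}

In this section and the next we assume the hypotheses of Theorem \ref{thm:wall}. Suppose that $V,V+W\in\cU$ and that $W$ is supported in $Q_3$. For $s\ge s_*$, the function $W$ vanishes on both Mather sets. By F4, the two potentials have the same $\alpha(s)$ and the same minimizing measures. In particular, $V\in\cR$ implies $V+W\in\cR$.

\subsection{Transitions and links}
Let $V\in\cR\cap\cU$. For each rational $s\ge s_*$, fix a recurrent point of the time-one map in the support of the minimizing measure. Write $\sigma(x)=\sigma(x,0)$, and let $a_s^\pm\in\hat M$ be the lifts of its base point, with $\pm\sigma(a_s^\pm)>3$. The same choices serve for the potentials $V+W$ above. Let $\hat c_s$ be defined like $c_s$, with curves in $\hat M$.

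A step $(x,y)$ in $\hat M$ is \emph{crossing} unless $\sigma>1$ at both ends or $\sigma<-1$ at both ends. Let $s^-<s^+$ be rational. A \emph{transition} is a path $x_0,\dots,x_n$ from $a^-_{s^-}$ to $a^+_{s^+}$, with labels $l_k\in\{s^-,s^+\}$ such that
\[
\sigma(x_k)\le1\ \text{ if }l_k=s^-,\qquad \sigma(x_k)\ge-1\ \text{ if }l_k=s^+.
\]
The label can change only across a crossing step. The labels are \emph{standard} if $l_k=s^+$ exactly when $\sigma(x_k)\ge0$. For $F\in C^\infty(M)$, the cost of a labelled path is
\begin{equation}\label{eq:S}
S_F=\sum_{k=0}^{n-1}\Big[\hat c_{l_k}(x_k,x_{k+1})+(l_k-l_{k+1})F(\pi x_{k+1})\Big].
\end{equation}

\begin{defn}\label{def:link}
The pair $(s^-,s^+)$ is a \emph{link} if there are a compact set $Z\subset M$, a function $F\in C^\infty(M)$ and $\eps>0$ such that:
\begin{enumerate}
\item[(L1)] $dF=\omega$ on $Z$, and the set $|\sigma|(Z)\subset\R$ has measure less than $1/2$;
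\item[(L2)] the infimum $b$ of $S_F$ over transitions with standard labels is finite, and in every transition with $S_F\le b+\eps$ both ends of every crossing step lie over $Z$.
\end{enumerate}
\end{defn}

\subsection{Chains of links are generic}
Let $\cW$ be the space of smooth functions supported in $Q_2$, and put $\cW_V=\{W\in\cW:V+W\in\cU\}$.

\begin{prop}\label{prop:links}
Let $V\in\cR\cap\cU$, and let $n\ge s_*$ be an integer. For all $W$ in an open dense subset of $\cW_V$, the interval $[n,n+1]$ has a subdivision into equal parts whose consecutive points form links for $V+W$.
\end{prop}

\begin{proof}
Since $V+W\in\cR\cap\cU$ for every $W\in\cW_V$, it suffices to find open sets of such $W$ arbitrarily close to $0$. Let $\eta$ be the mesh of the subdivision, and $(s^-,s^+)$ a consecutive pair. The mesh is chosen last. All other constants are independent of $\eta$ and of the pair.

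\smallskip
\emph{Step 1. Transitions of bounded cost spend a bounded time in the wall.}
Choose a smooth $\psi:Q\to[0,1]$, equal to $1$ on $Q_2$ and supported in $Q_3$. Choose $\kappa>0$ with $V+2\kappa\psi\in\cU$. Let $u_s=\Phi_s(x_*,\cdot)$, computed for $V+2\kappa\psi$ and lifted to $\hat M$. By Lemma \ref{lem:cont}, $u_s$ depends continuously on $s\in[n,n+1]$ in the uniform norm.

We consider potentials $V+W$ with $W\in\cW_V$ and $\|W\|_{C^2}<\kappa$. Then $2\kappa\psi-W\ge\kappa\psi$. By F2, the action for $V+W$ of any curve $\gamma:[0,1]\to\hat M$ satisfies
\begin{equation}\label{eq:strict}
A_s(\gamma)\ge u_s(\gamma(1))-u_s(\gamma(0))+\kappa\int_\gamma\psi\,dt.
\end{equation}

Let $R$ bound the speeds of the minimizers. Choose a small $\tau$, the reciprocal of an integer, with two properties. First, $\sigma$ changes by at most $1/4$ in time $\tau$ along curves of speed at most $R$. Second, two solutions $[0,1]\to M$ of speed at most $R$ that are $2\delta$-close at times $t$ and $t+\tau$ are $C_1\delta$-close throughout, for all $\delta>0$ and some fixed $C_1$. The second property holds because, for short times, the final position is a bi-Lipschitz function of the initial velocity.

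A filled crossing step meets $Q_1$, so it contributes at least $\tau$ to $\int\psi\,dt$. Take $\eta$ so small that $\|u_{s^+}-u_{s^-}\|_\infty+\eta\le\kappa\tau/2$. Summing \eqref{eq:strict} over a filled transition $\gamma$ gives, whenever $|F|\le1$,
\begin{equation}\label{eq:budget}
S_F\ge-2\max_s\|u_s\|_\infty+\frac\kappa2\int_\gamma\psi\,dt.
\end{equation}
The transition with a single step has $S_F\le C_0$, for a constant $C_0$.

A \emph{mark} of $\gamma$ is a point $(\pi\gamma(t),t\bmod1)\in Q_{3/2}$ with $t\in\tau\Z$. It is \emph{deep} if it lies in $Q_{5/4}$. Every crossing step has deep marks at two consecutive times of $\tau\Z$. Every mark is adjacent to a time interval of length $\tau$ on which $\psi=1$. By \eqref{eq:budget}, there is an integer $K$ such that
\begin{equation}\label{eq:K}
\begin{gathered}
\text{if }S_F\le C_0+1,\text{ then }\textstyle\int_\gamma\psi\,dt\le K,\text{ and $\gamma$ has}\\
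\text{at most $K$ marks and at most $K$ crossing steps.}
\end{gathered}
\end{equation}

\smallskip
\emph{Step 2. A finite-dimensional family of potentials.}
Choose $\delta>0$ so small that the following hold. The $\delta$-neighborhood of $Q_{5/4}$ lies in $Q_{3/2}$. Every union $Z$ of at most $8K^2$ closed balls of radius $C_1\delta$ in $M$ satisfies (L1) for some $F$ with $|F|\le1$. For the latter, note that the components of a small neighborhood of $Z$ have diameter $O(\delta)$. On them $\omega$ has small primitives, which we multiply by a cut-off function.

Choose smooth $W_1,\dots,W_\nu:Q\to[0,1]$, with very small supports in $Q_2$, such that the interiors of the sets $\{W_i=1\}$ cover $Q_{5/4}$. Put $m_i(\gamma)=\int_\gamma W_i\,dt$. Since speeds are at most $R$, there is $c>0$ such that each $(x,t)\in Q_{5/4}$ with $t\in\tau\Z/\Z$ has an index $i$ for which, for all filled transitions,
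\begin{equation}\label{eq:bump}
\begin{aligned}
m_i(\gamma)&\ge c&&\text{if $(x,t)$ is a mark of $\gamma$},\\
m_i(\gamma)&=0&&\text{if $\gamma$ has no mark $(x',t)$ with $\operatorname{dist}(x,x')\le\delta$}.
\end{aligned}
\end{equation}
Write $W_w=\sum w_iW_i$. Fix an arbitrarily small open cube $I$ about $0\in\R^\nu$ on which $W_w\in\cW_V$ and $\|W_w\|_{C^2}<\kappa$.

\smallskip
\emph{Step 3. Most parameters are good for all pairs.}
Let $b(w)$ be the infimum of $S_0$, for $V+W_w$, over transitions with standard labels. Such a transition, with any filling, is called \emph{cheap} if $S_0\le b(w)+C_2\eta$. The constant $C_2$ is specified in Step 4, and we take $C_2\eta\le1$, so that \eqref{eq:K} applies.

Call $w$ \emph{good} if there are two cheap transitions such that every deep mark of every cheap transition is within $\delta$ of one of their marks with the same time coordinate.

Suppose that $w$ is not good. Pick any cheap $\gamma_0$. There is a cheap $\gamma_1$ with a deep mark that is not close, in this sense, to any mark of $\gamma_0$. There is then a cheap $\gamma_2$ with a deep mark not close to any mark of $\gamma_0$ or $\gamma_1$. By \eqref{eq:bump} there are indices $i,j$ with
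\[
m_i(\gamma_0)=0,\quad m_i(\gamma_1)\ge c,\qquad
m_j(\gamma_0)=m_j(\gamma_1)=0,\quad m_j(\gamma_2)\ge c.
\]
So $i\neq j$, and the three points $(m_i,m_j)$ span a triangle in $[0,K]^2$ of area at least $c^2/2$. Its inradius is bounded below in terms of $c$ and $K$.

Apply Lemma \ref{lem:triangle} to the set $\mathcal P$ of all piecewise smooth curves from $a^-_{s^-}$ to $a^+_{s^+}$ of integer duration. Let $A$ be the sum of the actions for $V$ of the unit pieces, with standard labels. Since $\alpha$ does not depend on $w$, the corresponding sum for $V+W_w$ is $A-w\cdot m$, and its infimum is $b(w)$. Thus the parameters that are not good lie in a set of measure $O(\eta^2)$. There are $1/\eta$ pairs. For small $\eta$, some $w\in I$ is therefore good for all of them.

\smallskip
\emph{Step 4. Good parameters give links.}
Fix such a $w$ and a pair. The two distinguished transitions have at most $2K$ marks. Each crossing step of a cheap transition passes within $\delta$ of two of these marks, at consecutive times of $\tau\Z$. There are at most $4K^2$ choices for the two marks. By the choice of $\tau$, the ends of all these steps lie over a union $Z$ of at most $8K^2$ closed balls of radius $C_1\delta$. Take $F$ as in Step 2.

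Let $W\in\cW_V$ satisfy $\|W\|_{C^2}<\kappa$ and $\|W-W_w\|_\infty<\eta$. For a given sequence of points we compare two costs: $S_F$ for $V+W$ with any allowed labels, and $S_0$ for $V+W_w$ with standard labels. If either is at most $C_0+1$, the other exceeds it by at most $C_3\eta$. Indeed, use the filling of the former as a competitor for the latter. By \eqref{eq:K}, changing the potential costs at most $K\eta$. The labels and $F$ matter only on the at most $K$ crossing steps, each of which contributes $O(\eta)$. The constant $C_3$ depends only on the data of Step 1, and we set $C_2=2C_3+1$.

It follows that the infimum $b$ in (L2) for $V+W$, which is finite by \eqref{eq:budget}, is at most $b(w)+C_3\eta$. Any transition with $S_F\le b+\eta$ then becomes cheap when given standard labels. Whether a step is crossing depends only on its ends, so (L2) holds with $\eps=\eta$. Hence all the pairs are links for every $W$ near $W_w$.
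\end{proof}

\section{Existence of orbits following chains of links}\label{sec:orbits}

\subsection{Concatenation}

\begin{prop}\label{prop:chain}
Let $V\in\cR\cap\cU$. Suppose that $s_*\le s_0<s_1<\cdots$ are rational, that $s_j\to\infty$, and that every $(s_j,s_{j+1})$ is a link. Then $V$ is escaping.
\end{prop}

\begin{proof}
The orbit will alternate between the two sides of the wall. Put $\sigma_j=(-1)^{j+1}\sigma$, and let $a_j$ be the one of $a^\pm_{s_j}$ with $\sigma_j(a_j)>3$. Let $Z_j,F_j,\eps_j,b_j$ be the data of the $j$-th link, with $Z_{-1}=\emptyset$ and $\eps_{-1}=\eps_0$. For odd $j$ we apply $\iota$ to its transitions, so that they always go from $a_j$ to $a_{j+1}$. By (L1) we can choose
\[
\lambda_j\in(0,1)\setminus|\sigma|(Z_{j-1}\cup Z_j),\qquad\text{and we put}\quad D_j=\{\sigma_j\ge-\lambda_j\}\subset\hat M.
\]

\smallskip
\emph{Step 1. Choice of constants.}
The lifted Mather orbit of $a_j$ stays in $\{\sigma_j>3\}$, and so it returns arbitrarily close to $a_j$. By F2 and F3, its action up to a return is at most a constant times the return distance. Hence there is a ball $B_j\subset\{\sigma_j>1\}$ about $a_j$ such that, for arbitrarily large $r$,
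\begin{equation}\label{eq:loop}
\begin{gathered}
\text{any two points of $B_j$ are joined by a path in $D_j$ with $r$ steps}\\
\text{and $\hat c_{s_j}$-cost at most }\min(\eps_{j-1},\eps_j)/5.
\end{gathered}
\end{equation}
Using the same orbit, any two points of $D_j$ can be joined in $D_j$, with any number $n\ge2$ of steps, at cost at most $3\max|\hat c_{s_j}|$. By Lemma \ref{lem:cont}(a) there is $n_j\ge2$ such that every path in $D_j$ with $n_j$ steps and at most this cost visits $B_j$. Here we use that the minimizing measure is unique and that $\iota B_j\cap D_j=\emptyset$.

Fix $r_j>n_j$ for which \eqref{eq:loop} holds. Fix a transition $P_j$ with standard labels and cost at most $b_j+\eps_j/5$, and let $p_j$ be its number of steps.

\smallskip
\emph{Step 2. A constrained minimum.}
Fix $J$. A \emph{configuration} is a labelled path starting at $a_0$, made of waiting blocks $0,\dots,J$ joined by passages, subject to these rules:
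\begin{itemize}
\item block $j$ has $n_j$ steps, and all its points have label $s_j$;
\item the passage from block $j$ to block $j+1$ has between $1$ and $r_j+p_j+r_{j+1}$ steps, and its points have labels $s_j$ or $s_{j+1}$;
\item every point with label $s_j$ lies in $D_j$.
\end{itemize}
Its cost is given by \eqref{eq:S}, with $F_j$ in the $j$-th passage. The configurations form a non-empty finite union of compact sets, on each of which the cost is continuous. Take a configuration of least cost.

By minimality and Step 1, block $j$ contains a point $y_j\in B_j$. We take $y_0=a_0$. Consider the piece from $y_j$ to $y_{j+1}$. Replace it by $r_j$ steps from $y_j$ to $a_j$ as in \eqref{eq:loop}, followed by $P_j$, followed by $r_{j+1}$ steps from $a_{j+1}$ to $y_{j+1}$. The result is again a configuration, since $r_j>n_j$ and $r_{j+1}>n_{j+1}$ leave room to complete the two blocks. Therefore the original piece costs at most $b_j+3\eps_j/5$.

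Now extend the original piece at both ends by paths as in \eqref{eq:loop}. This gives a transition from $a_j$ to $a_{j+1}$ of cost at most $b_j+\eps_j$. By (L2), \emph{both ends of every crossing step between $y_j$ and $y_{j+1}$ lie over $Z_j$.}

\smallskip
\emph{Step 3. The minimum is an orbit.}
Let $x$ be a point of the configuration strictly between $y_0$ and $y_J$, with label $l=s_j$. If $\sigma_j(x)=-\lambda_j$, the steps adjacent to $x$ are crossing. Then $\pi x\in Z_{j-1}\cup Z_j$, contrary to the choice of $\lambda_j$. So $x$ is interior to $D_j$ and can be varied freely.

Fill the configuration. Let $l'$ be the label of the preceding point, and let $p^-,p^+$ be the incoming and outgoing momenta at $x$. The first variation formula gives
\[
0=(p^--\omega_{l'})-(p^+-\omega_l)+(l'-l)\,dF=p^--p^++(l'-l)(dF-\omega).
\]
If $l'\neq l$, the incoming step is crossing, so $dF=\omega$ at $\pi x$. In both cases $p^-=p^+$. The filled configuration is thus a solution between $y_0$ and $y_J$.

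\smallskip
\emph{Step 4. The limit.}
As a competitor for a step with label $s$, use a curve that winds a small multiple of $s$ times around a loop on which $\int\omega>0$. This shows that the minimizer has $\int(L_V-\omega_s)\,dt\le-cs^2+C$, with $c>0$ and $C$ independent of $s$. Its length is therefore at least $c's-C'$ with $c'>0$. A bound of the same form holds for its speed at all times, since the speed varies by at most $\|\nabla V\|_\infty$ during a step.

The first step has label $s_0$, so the initial velocities are bounded as $J\to\infty$. After time $\sum_{i<j}(n_i+r_i+p_i+r_{i+1})$ all labels are at least $s_j$, whatever $J$ is. A subsequence of our solutions therefore converges to a solution on $[0,\infty)$ whose speed tends to infinity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wall}}
Let $V\in\cR\cap\cU$. Proposition \ref{prop:links}, applied to all $n\ge s_*$, and Proposition \ref{prop:chain} show that $V+W$ is escaping for a residual set of $W\in\cW_V$.

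The set of escaping potentials is the projection of a Borel subset of $C^\infty(Q)\times TM$, so it has the Baire property. If it were not residual in $\cU$, its complement would be residual in a non-empty open set $\cU'\subset\cU$. The map $(V,W)\mapsto V+W$ on $C^\infty(Q)\times\cW$ is continuous and open. So $V+W$ would fail to be escaping on a residual subset of a product $\cU''\times\cW'$ of non-empty open sets, with $\cU''\subset\cU'$ and $\cU''+\cW'\subset\cU'$. By the Kuratowski--Ulam theorem and Lemma \ref{lem:generic}, for some $V\in\cR\cap\cU''$ it would fail for a residual set of $W\in\cW'$. This contradicts the first paragraph. \qed

\section{Walls at high energy}\label{sec:walls}

\subsection{A criterion}
Given a function $u$ on $M$, the \emph{reduced action} of $\gamma:[0,1]\to M$ is $\tilde A(\gamma)=A_s(\gamma)-u(\gamma(1))+u(\gamma(0))$. Similarly, put $\tilde\Phi(x,y)=\Phi_s(x,y)-u(y)+u(x)$.

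\begin{lem}\label{lem:wall}
Fix a wall, $V$, $s$ and $u$. Suppose that there are sets $B_1,\dots,B_q\subset M$ and non-negative numbers $\eps,\eps_i,\kappa$, with $q\eps+\sum\eps_i<\kappa$, such that:
\begin{enumerate}
\item every minimizer $\gamma:[0,1]\to M$ has $\tilde A(\gamma)\ge-\eps$; moreover $\tilde A(\gamma)\ge0$ if $\gamma(0)\notin\bigcup B_i$, and $\tilde A(\gamma)\ge\kappa$ if $\gamma$ meets $Q_3$;
\item $\tilde\Phi\le\eps_i$ on $B_i\times B_i$.
\end{enumerate}
Then no orbit of the Mather set meets $Q_3$.
\end{lem}

\begin{proof}
Prune an arbitrary path. By F2, a deleted portion from $x\in B_i$ to $y\in B_i$ has reduced cost at least $-\tilde\Phi(y,x)\ge-\eps_i$. The remaining steps contribute at least $-q\eps$. Thus $\tilde\Phi>-\kappa$ everywhere. By F2 and F3, a unit piece $\gamma$ of a Mather orbit is a minimizer, and $\tilde A(\gamma)=-\tilde\Phi(\gamma(1),\gamma(0))<\kappa$. So it does not meet $Q_3$.
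\end{proof}

\subsection{Proof of Theorem \ref{thm:torus} for non-flat two-tori and in case (iii)}
We use three results on the unperturbed geodesic flow.
\begin{itemize}
\item If the shortest closed geodesics of every primitive homology class cover $\T^2$, then the metric is flat \cite{In,Ban}.
\item On a closed surface, let $h\ne0$ be a real multiple of an integer homology class. For cohomology classes in the relative interior of the Legendre transform of $h$, the Aubry set equals the Mather set and consists of periodic orbits \cite{Mas}.
\item If $[\omega]$ has critical value $1/2$, there is $u_0\in C^1(M)$ such that $\varpi=\omega+du_0$ satisfies $|\varpi|\le1$, with equality exactly on the projected Aubry set $\cA$ \cite{FS}. The orbits of the Aubry set have unit speed, satisfy $\varpi(\dot x)=1$, and form a Lipschitz graph over $\cA$.
\end{itemize}

\emph{The wall.}
On a non-flat $\T^2$, choose a primitive class $h$ whose shortest closed geodesics do not cover the torus. Take $[\omega]$ as in the second result, scaled to have critical value $1/2$. Then $\cA$ is a compact union of disjoint simple closed geodesics, each of length equal to its integral of $\omega$. They are therefore essential and lie in a single primitive class. This class is $h$, since they carry a measure whose homology is a positive multiple of $h$. As $|\varpi|\le1$, they are shortest in their class. Hence $\cA\neq\T^2$, and its complement contains an essential annulus. The double cover defined by intersection with $h$ modulo $2$ is thus trivial over a neighborhood of $\cA$.

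In case (iii), scale the given class in the same way. A non-zero class of $H^1(M;\Z/2)$ that vanishes on the closed geodesics defines a double cover with the same property. In both cases, take $\sigma$ odd under $\iota$, independent of time, and equal to $\pm4$ on the two sheets over a smaller neighborhood of $\cA$.

\smallskip
\emph{Lower bounds.}
Take $\omega_0=0$ and $u=su_0$, and let $\|V\|_\infty<R$. Then $|\alpha(s)-s^2/2|\le R$. Hence $|\tilde A-E_s|\le2R$, where
\[
E_s(\gamma)=\int_0^1\Big(\frac{|\dot\gamma|^2+s^2}2-s\varpi(\dot\gamma)\Big)dt
\ \ge\ \int_0^1(1-|\varpi|)\frac{|\dot\gamma|^2+s^2}2\,dt.
\]
Suppose that $\gamma$ has a point at distance at least $2\rho$ from $\cA$. Either it stays at distance at least $\rho$, or it travels a length at least $\rho$ in that region. In both cases
\begin{equation}\label{eq:away}
E_s(\gamma)\ge c(\rho)s\qquad(s\ge1),
\end{equation}
with $c(\rho)>0$. In particular there is $\kappa_0>0$ such that, for large $s$, every curve meeting $Q_3$ has $\tilde A\ge\kappa_0s$.

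\smallskip
\emph{Upper bounds.}
Let $\Delta(x,y)$ be the infimum of $\int(|\dot\gamma|-\varpi(\dot\gamma))\,dt$ over curves from $x$ to $y$. It satisfies the triangle inequality and $0\le\Delta\le2\operatorname{dist}$. It vanishes when $x,y$ lie on the same closed geodesic of $\cA$. We claim that $\cA$ is a finite union of sets $\cA_1,\dots,\cA_q$ with
\begin{equation}\label{eq:cover}
\sum_i\Delta_i\le\kappa_0/4,\qquad\Delta_i=\sup_{\cA_i\times\cA_i}\Delta.
\end{equation}
In case (iii), take the closed geodesics themselves.

On $\T^2$, let $z,z'\in\cA$ be at a small distance $\delta$. By the Lipschitz graph property, their closed geodesics have lifts $\gamma,\gamma':[0,T_0]\to\R^2$ that are $O(\delta)$-close in $C^1$, where $T_0$ is the common length. Consider the curves
\[
\gamma+\frac t{T_0}(\gamma'-\gamma),\qquad\gamma'-\frac t{T_0}(\gamma'-\gamma).
\]
On the torus they go from $z$ to $z'$ and back, and together form a loop in the class $2h$. The integral of $\varpi$ on this loop is $2T_0$. Its length is $2T_0+O(\delta^2)$, because the first order terms cancel. Thus $\Delta(z,z')=O(\delta^2)$. Now fix a smooth loop having intersection number one with $h$, and cut it into $q$ arcs of equal length. Let $\cA_i$ be the union of the geodesics of $\cA$ that meet the $i$-th arc, discarding empty sets. Then $\sum\Delta_i=O(1/q)$, which proves \eqref{eq:cover}.

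Choose $\rho$ with $8q\rho\le\kappa_0/4$, and let $B_i$ be the $2\rho$-neighborhood of $\cA_i$. For $x,y\in B_i$ there is $z\in\cA_i$ with $\Delta(x,z)+\Delta(z,y)\le\Delta_i+8\rho$. Take nearly optimal curves from $x$ to $z$ and from $z$ to $y$. For a given accuracy their lengths can be bounded uniformly, by compactness. Insert turns around the closed geodesic through $z$ until the total length is $S=s+O(1)$. Traversed at constant speed in unit time, this curve has
\[
E_s=\tfrac12(S-s)^2+s\Big(S-\int\varpi\Big)\le s(\Delta_i+8\rho)+o(s).
\]

Together with \eqref{eq:away}, this verifies the hypotheses of Lemma \ref{lem:wall} for all large $s$, with
\[
\eps=2R,\qquad\eps_i=s(\Delta_i+8\rho)+o(s),\qquad\kappa=\kappa_0s,
\]
uniformly in $\|V\|_\infty<R$. So Theorem \ref{thm:wall} applies to $\cU=\{\|V\|_\infty<R\}$ for every $R$. \qed

\subsection{Proof of Theorem \ref{thm:torus} for flat tori}
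Here the wall is created by the potential. Let $y:M\to\R/\Z$ be a surjective homomorphism with connected fibers. Choose a constant unit vector $e$, tangent to the fibers, whose flow is uniquely ergodic on each fiber. Let $\omega$ be the dual $1$-form.

Fix $V_0\in C^\infty(Q)$, and let $\bar V_0(y,t)$ be its average over the fibers. On the circle consider $\bar L=\frac12|dy|^{-2}\dot y^2-\bar V_0$. By Aubry--Mather theory at rotation number zero \cite{M91}, there are $\beta\in\R$ and a $1$-periodic orbit $y_*:\R\to\R$ that carries a minimizing measure of $\bar L-\beta\,dy$. Let $\bar\alpha$ be the corresponding critical value, and $\bar u$ a function as in F2. Put
\[
f=\sin^2\pi(y-y_*(t)),\qquad V_1=V_0-\zeta f,\qquad\omega_0=\beta\,dy,\qquad u=\bar u\circ y,
\]
where $\zeta>0$ is arbitrarily small. The wall is $\sigma=4\cos\pi(y-y_*(t))$, on the double cover where $y\in\R/2\Z$. For curves on the circle,
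\[
\bar E(y):=\int_0^1(\bar L-\beta\dot y+\bar\alpha+\zeta f)\,dt-\bar u(y(1))+\bar u(y(0))\ \ge\ \zeta\int_0^1f\,dt,
\]
and $\bar E(y_*)=0$.

Let $\|V-V_1\|_\infty<\eps/4$, with $\eps\le1$. Write curves as $\gamma(t)=\xi(t)+ste$, and let $\dot\xi^\parallel$ be the component of $\dot\xi$ tangent to the fibers. Comparison with a straight segment $\xi$ shows that minimizers satisfy $\int_0^1|\dot\xi|^2dt\le C$, with $C$ independent of $s$ and $V$. We take $C$ large enough to include the test curves used below. These curves $\xi$ are equicontinuous. So, by unique ergodicity, replacing $V_1$ by its fiber average changes $\int_\gamma V_1\,dt$ by $o(1)$, uniformly as $s\to\infty$. For large $s$ we get
\[
\Big|\tilde A(\gamma)-\tfrac12\int_0^1|\dot\xi^\parallel|^2dt-\bar E(y\circ\gamma)-a\Big|\le\frac\eps2,
\qquad a=\alpha(s)-\frac{s^2}2-\bar\alpha.
\]
Long Mather orbits have bounded action, so $a\le\eps/2$. Long curves with $y=y_*$ and $\dot\xi^\parallel=0$ have action bounded below by F2, so $a\ge-\eps/2$. Therefore
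\begin{equation}\label{eq:average}
\Big|\tilde A(\gamma)-\tfrac12\int_0^1|\dot\xi^\parallel|^2dt-\bar E(y\circ\gamma)\Big|\le\eps.
\end{equation}

By equicontinuity there is $\kappa>0$, independent of $\eps$ and $s$, such that $\zeta\int f\,dt\ge2\kappa$ for every minimizer that meets $Q_3$. Let $B_1=\{|y-y_*(0)|<\rho\}$. In the same way, $\zeta\int f\,dt\ge c(\rho)>0$ for minimizers starting outside $B_1$.

Two points of $B_1$ can be joined in $k$ steps as follows. Take $y=y_*$, except for corrections of size $O(\rho)$ in the first and last steps, and take $\dot\xi^\parallel$ constant of size $O(1/k)$. By \eqref{eq:average},
\[
\tilde\Phi\le O(\rho+1/k)+k\eps\qquad\text{on }B_1\times B_1.
\]
Choose $\rho$ small and $k$ large, and then $\eps$ small. Lemma \ref{lem:wall} now applies with $q=1$ for all large $s$. Hence Theorem \ref{thm:wall} applies to $\cU=\{\|V-V_1\|_\infty<\eps/4\}$.

As $V_0$ and $\zeta$ vary, these open sets have dense union in $C^\infty(Q)$, and countably many of them have the same union. So the escaping potentials are residual. This proves (ii) and completes (i). \qed

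\end{document}
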